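# The $n^{1/3}$ law for the stationary heat current in an anharmonic chain with thermostatted ends

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a Fermi–Pasta–Ulam–Tsingou chain of $n$ springs with a conservative exchange noise and a Langevin thermostat at each end. The temperature $T$ satisfies $T\sqrt n\to\theta$. For every friction, we prove that the stationary linear-response conductivity divided by $\sqrt n$ converges, and so does the stationary energy profile. The limit solves a kinetic equation with a reflection–absorption boundary condition, whose scattering operator is that of the stochastic Burgers equation. When $\theta$ is then sent to infinity, the conductivity is of exact order $(n/T)^{1/3}$. For thermostats that do not reflect sound, we compute the constant and the limiting profile.

## 1. Introduction

This paper concerns heat conduction in a chain of $n+1$ unit masses joined by anharmonic springs. The momenta $p_0,\dots,p_n$ and the stretches $r_{1/2},\dots,r_{n-1/2}$ evolve according to

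$$
\begin{cases}
dr_x=(p_{x+1/2}-p_{x-1/2})\,dt,\\
dp_x=\big(V'(r_{x+1/2})-V'(r_{x-1/2})\big)dt+1_{x\in\{0,n\}}\big(-\tilde\gamma p_x\,dt+\sqrt{2\tilde\gamma T_x}\,dw_x\big).
\end{cases}\tag{1.1}
$$

Here $w_0,w_n$ are independent Brownian motions, $\tilde\gamma>0$ is the *friction*, and the two missing springs exert no force. The basic example is $V(r)=r^2/2+\alpha r^3/6+\beta r^4/24$. In addition, each pair of neighbouring momenta and each pair of neighbouring stretches is exchanged at rate $\gamma>0$. Such a noise conserves energy, momentum and length, see [2, 6].

Let the right thermostat have temperature $T$ and the left one $T+\delta$. To first order in $\delta$, the stationary current is $\kappa_n\delta/n$ and the mean energy near the site $ny$ is raised by $\delta\,\vartheta_n(y)$. We want to find the *conductivity* $\kappa_n$ and the *profile* $\vartheta_n$ for large $n$.

The effect of a thermostat on anomalous transport has been studied for harmonic chains. With weak noise, their energy obeys a kinetic equation in which the thermostat reflects, transmits or absorbs phonons. Its fractional diffusion limit was found by Komorowski, Olla and Ryzhik [20], and by Bogdan, Komorowski and Marino [7] when the absorption degenerates. Komorowski and Olla [19] then obtained a fractional heat equation with boundary conditions directly from the harmonic chain, and conjectured similar conditions for nonlinear dynamics. In the harmonic chain the conductivity exponent is $1/2$. For $\alpha\ne0$, fluctuating hydrodynamics predicts $\kappa_n\sim n^{1/3}$ instead [24, 3, 26]; see [22] for a recent review.

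We derive this law, and the boundary conditions, at low temperature. The limit is described by the sequences $Y^\pm(y)=(Y^\pm_m(y))_{m\ge2}$ of $m$-point correlations of the right- and left-moving sound waves at $y\in(0,1)$. Write $Y^\pm=W^\pm+\vartheta J$, where $\vartheta J$ is the contribution of local equilibrium. Then

$$
\pm\partial_yY^\pm=\mathcal LW^\pm,\qquad (W^+-W^-,J)=j,\tag{1.2}
$$

where $\mathcal L$ is the Fokker–Planck operator of the stochastic Burgers equation and the constant $j$ is the current. With $\rho:=(\tilde\gamma-1)/(\tilde\gamma+1)$, the boundary conditions are

$$
Y_m^+(0)=\rho^mY_m^-(0)+(1-\rho^2)\vartheta_LJ_m,\qquad Y_m^-(1)=\rho^mY_m^+(1)+(1-\rho^2)\vartheta_RJ_m.\tag{1.3}
$$

Here is an informal statement of our result; the precise one is in Section 2.4.

**Main Theorem.** *Let $T\sqrt n\to\theta$. Then $\kappa_n/\sqrt n\to\mathcal K(\theta,\tilde\gamma):=j$ and $\vartheta_n\to\vartheta$, where $j$ and $\vartheta$ come from the unique solution of (1.2)–(1.3) with $\vartheta_L=1$, $\vartheta_R=0$. For every friction,*

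$$
\frac{2\tilde\gamma}{1+\tilde\gamma^2}\le\frac{\mathcal K(\theta,\tilde\gamma)}{\mathcal K(\theta,1)}\le\frac{1+\tilde\gamma^2}{2\tilde\gamma}.\tag{1.4}
$$

*If $\alpha\neq0$ and $\tilde\gamma=1$, then*

$$
\lim_{\theta\to\infty}\lim_{n\to\infty}\Big(\frac{\alpha^2T}{4n}\Big)^{1/3}\kappa_n=c_*:=\frac{8\pi\,m_{\rm KPZ}}{9\,\mathrm B(5/6,5/6)}\approx1.01,\tag{1.5}
$$

*and the moments of $\vartheta$ converge, as $\theta\to\infty$, to those of*

$$
\vartheta_\infty(y):=\frac1{\mathrm B(5/6,5/6)}\int_y^1\big(s(1-s)\big)^{-1/6}ds.\tag{1.6}
$$

*Here $\mathrm B$ is the beta function and $m_{\rm KPZ}\approx0.51$ is the second moment of the Prähofer–Spohn scaling function [25].*

**Remark 1.1.** For $m=2$, condition (1.3) is the one-sided form of the interface condition of [7, 20], with reflection probability $\rho^2$ and absorption probability $1-\rho^2$. In the anharmonic chain $\mathcal L$ couples all orders $m$, and each order has its own reflection coefficient. The constant in (1.5) does not depend on the noise rate $\gamma$.

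**Remark 1.2.** The theorem concerns linear response, with a noise that acts on both momenta and stretches. By a diagonal argument, (1.5) holds along some sequences with $T\sqrt n\to\infty$, but we obtain no rate. The $n^{1/3}$ law at a fixed temperature is not proved here.

Without thermostats, the $3/4$-fractional heat equation was derived for harmonic chains in [17, 4]. Its persistence under a sufficiently weak anharmonicity was shown in [5, 12] for the model of [6]. Hayashi and Olla [16] proved that the sound modes of a weakly anharmonic chain converge to two stochastic Burgers equations; see also [12]. On the heuristic side, van Beijeren [3] expressed the current correlations through the Prähofer–Spohn function. Cividini, Kundu, Miron and Mukamel [9] proposed a non-local equation for the profile, of the kind we obtain in Theorem 2.4. We know of no published derivation of the exponent $1/3$ for the stationary current of an anharmonic chain.

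The proof starts from the entropy production, which is the only a priori bound available in the stationary state. We first show that no correlation of the chain relaxes on the diffusive time scale. This replaces a spectral gap estimate. We then test the stationarity equation against local Gibbs states that carry a sound wave of length $\sqrt n$ and its reflection. The limit $\theta\to\infty$ uses known results on the KPZ equation and Szegő's prediction theory. The treatment of the quadratic terms is a form of the second-order Boltzmann–Gibbs principle of [13]. The truncation in the order $m$ follows the graded sector condition [18] and its use for the Burgers generator in [15].

Section 2 contains the definitions and statements. In Section 3 we deduce the convergence from a compactness result, which is proved in Section 5 using the estimates of Section 4. Sections 6 and 7 treat non-reflecting thermostats and the limit $\theta\to\infty$. Two auxiliary facts are proved in the Appendix.

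## 2. Preliminaries

### 2.1. Precise assumptions on the model

We write $f\preceq g$ if $f\le Cg$ with a constant independent of the asymptotic parameter. The potential is a polynomial with

$$
V(0)=0,\qquad V''(0)=1,\qquad V'''(0)=\alpha,\qquad rV'(r)\ge c_0r^2
$$

for some $c_0>0$. For the quartic example it suffices that $3\alpha^2<8\beta$. The temperature $T=T(n)>0$ satisfies $T\sqrt n\to\theta\in[0,\infty)$. Put

$$
N:=\sqrt n,\qquad\varepsilon:=\sqrt T\preceq N^{-1/2},\qquad G:=-\alpha\sqrt{\theta/32}.
$$

After dividing $r$ and $p$ by $\varepsilon$, the temperature is $1$ and the potential is $\varepsilon^{-2}V(\varepsilon r)$. We denote the latter by $V$ again, so that

$$
V'(r)=r+\tfrac12\alpha\varepsilon r^2+O(\varepsilon^2).\tag{2.1}
$$

Let $\Lambda:=\{0,\frac12,1,\dots,n\}$. Its sites are of two *types*, integer and half-integer. The triple $(\omega_x,e_x,\xi_x)$ stands for $(p_x,p_x^2/2,p_x)$ or $(r_x,V(r_x),V'(r_x))$, according to the type, and $\xi_x:=0$ outside $\Lambda$.

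Let $H:=\sum_xe_x$ and let $\mu$ be the product probability measure proportional to $e^{-H}d\omega$. We write $\langle\cdot\rangle$, $\langle\cdot,\cdot\rangle$, $\|\cdot\|$ for the mean, the bilinear pairing and the norm in $L^2(\mu)$, and $\bar g:=g-\langle g\rangle$. For functions of $\omega$, the symbol $O(\cdot)$ refers to every $L^q(\mu)$ norm with $q<\infty$.

At equal temperatures the generator is $L=A+\gamma S+\tilde\gamma(S_0+S_n)$, where

$$
A:=\sum_x(\xi_{x+1/2}-\xi_{x-1/2})\partial_{\omega_x},\qquad S:=\sum_{x\le n-1}\nabla_x,\qquad S_x:=\partial^2_{p_x}-p_x\partial_{p_x}.\tag{2.2}
$$

Here $\nabla_xg:=g\circ\pi_{x,x+1}-g$, and $\pi_{x,x'}$ exchanges two sites. Set $\mathcal D(g):=\sum_x\|\nabla_xg\|^2$. The class $\mathcal C$ of smooth functions with polynomially bounded derivatives is a core for $L$ and $L^*$, see the Appendix.

For $\lambda>0$, let $h:=\tilde\gamma(\lambda-L^*)^{-1}(p_0^2-1)$. This is the Abel mean, over times of order $1/\lambda$, of the linear response of the density to a unit increase of the left temperature. Define

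$$
\kappa_n(\lambda):=n\tilde\gamma\big(1-\langle h,p_0^2\rangle\big),\qquad\vartheta_n(y):=\langle h,e_x+e_{x+1/2}\rangle,\quad x=\lfloor ny\rfloor.\tag{2.3}
$$

Letting $\lambda\downarrow0$ at fixed $n$ gives the Green–Kubo formula for the stationary state of the open chain [21], which we take as the definition of $\kappa_n$. Our results hold for arbitrarily small $\lambda$, and hence for every limit point as $\lambda\downarrow0$. Pairing the equation for $h$ with $h$ yields

$$
\lambda\|h\|^2+\tfrac\gamma2\mathcal D(h)+\tilde\gamma\|\partial_{p_0}h-p_0\|^2+\tilde\gamma\|\partial_{p_n}h\|^2=\kappa_n(\lambda)/n.\tag{2.4}
$$

### 2.2. Weak solution of the limit equation

A *kernel of order* $m$ is a symmetric function on $\mathbb R^m$ that is invariant under the shifts $u\mapsto u+(s,\dots,s)$. Kernels are integrated over $u_1,\dots,u_{m-1}$ with $u_m=0$. With $U^*$ the complex conjugate, put

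$$
(W,U):=\frac1{m!}\int WU^*,\qquad|W|^2:=(W,W),\qquad|\nabla W|^2:=\sum_i|\partial_iW|^2.
$$

Let $\mathcal H^1$ be the corresponding Sobolev space and $\mathcal H^{-1}$ its dual. For sequences $W=(W_m)_{m\ge2}$ these expressions are summed over $m$. A *test kernel* is smooth and has compact support modulo shifts. Let $J:=\delta(u_1-u_2)\in\mathcal H^{-1}$, which has order $2$, so that $(W,J)=\frac12W_2(0,0)$.

For $U$ of order $m$ and $W$ of order $m+1$, let

$$
B_m(U,W):=\frac G{(m-1)!}\int\partial_1U(u_1,\dots,u_m)\,W(u_1,u_1,u_2,\dots,u_m).\tag{2.5}
$$

For a sequence $W$, with $W_1:=0$, and for $U$ of order $m$, define

$$
(\mathcal LW,U):=-\gamma(\nabla W_m,\nabla U)+B_m(U^*,W_{m+1})-B_{m-1}(W_{m-1},U^*).\tag{2.6}
$$

The next lemma is proved in the Appendix.

**Lemma 2.1.** *Uniformly in $m\ge2$,*

$$
|B_m(U,W)|\preceq m^{3/4}\min\big\{|U|^{1/2}|\nabla U|^{1/2}|\nabla W|,\ |\nabla U|\,|W|^{1/2}|\nabla W|^{1/2}\big\}.
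$$

In particular, $\mathcal LW$ depends only on $\nabla W$, and each of its components has $\mathcal H^{-1}$ norm at most $C_m|\nabla W|$. Put $d_m:=\sum_{|k-m|\le1}|\nabla W_k|^2$. If all $W_k$ are in $\mathcal H^1$, then

$$
\mathrm{Re}\sum_{k\le m}(\mathcal LW,W_k)=-\gamma\sum_{k\le m}|\nabla W_k|^2+\mathrm{Re}\,B_m(W_m^*,W_{m+1}),\tag{2.7}
$$

and Young's inequality gives, for every $\delta>0$,

$$
|B_m(W_m^*,W_{m+1})|+|B_{m-1}(W_{m-1},W_m^*)|\le\delta|W_m|^2+C_\delta\,m\,d_m.\tag{2.8}
$$

We shall combine this with the fact that $\liminf_m m\,a_m=0$ for every summable non-negative sequence.

**Definition 2.2.** Let $j\in\mathbb R$ and $\vartheta\in L^2(0,1)$. Let $W^\pm_m\in L^2(0,1;H^1_{\rm loc})$ be real kernels with $\int_0^1|\nabla W^\pm|^2dy<\infty$. They form a *solution* of (1.2)–(1.3) if $(W^+-W^-,J)=j$ a.e. and

$$
\sum_\pm\int_0^1\Big\{\pm\chi_\pm'\,(W^\pm+\vartheta J,U)+\chi_\pm(\mathcal LW^\pm,U)\Big\}dy+(1-\rho^2)(J,U)\big(\vartheta_L\chi_+(0)+\vartheta_R\chi_-(1)\big)=0.\tag{2.9}
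$$

Here $U$ is any test kernel of any order $m\ge2$. The functions $\chi_\pm$ are smooth, constant near $0$ and $1$, and satisfy $\chi_-(0)=\rho^m\chi_+(0)$ and $\chi_+(1)=\rho^m\chi_-(1)$.

### 2.3. The stochastic Burgers equation

Let $\eta=\partial_u\mathfrak h$ be the stationary Hopf–Cole solution on $\mathbb R$ of

$$
\partial_t\eta=\gamma\partial_u^2\eta-G\partial_u\eta^2+\sqrt{2\gamma}\,\partial_u\dot w,\tag{2.10}
$$

where $\dot w$ is space-time white noise. Each $\eta_t$ is a standard white noise. Let $\mathsf S_t(du)$ be its two-point function and $M(t):=\int u^2\,\mathsf S_t(du)$. We use the following published results. In (F2)–(F4) we assume $G\neq0$. By scaling, (F3) and (F4) may be stated for $\gamma=-G=1/2$ and $\mathfrak h(0,0)=0$.

**(F1)** [13, 14, 15] The process $\eta$ is an energy solution. For a functional $K$ of white noise with Wiener chaos kernels $K_m$, let $\|K\|_1^2:=\sum_m\frac1{m!}\int_{\mathbb R^m}(|K_m|^2+|\nabla K_m|^2)$, with dual norm $\|\cdot\|_{-1}$. Then $\mathbb E|\int_0^tK(\eta_s)ds|^2\preceq(t+t^2)\|K\|_{-1}^2$. Moreover, $\eta$ solves the martingale problem on polynomial cylinder functions. The adjoint of its generator is given by (2.6), with all orders $m\ge1$ and with integration over all variables.

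**(F2)** [1] $\mathsf S_t$ is a symmetric probability measure. We have $\int|u|^p\mathsf S_t(du)\preceq t^{2p/3}$ for $1\le p<3$ and large $t$, and

$$
v(t,u):=\mathrm{Var}\big(\mathfrak h(t,u)-\mathfrak h(0,0)\big)=|u|+2\int(u'-|u|)_+\,\mathsf S_t(du').\tag{2.11}
$$

**(F3)** [8, Theorem 2.17], [10, Theorems 1.13 and 1.14] After centring, $(t/2)^{-1/3}\mathfrak h(t,2^{1/3}t^{2/3}w)$ converges to the Baik–Rains law with parameter $w$. For $w=0$ it has bounded exponential moments as $t\to\infty$. If $g(w)$ is the variance of the limit, then $g''/4$ is the scaling function of [25].

**(F4)** [10, Theorem 1.4 and Proposition 1.9] For deterministic initial data, any two heights are positively quadrant dependent. Suppose that $(t/2)^{-1/3}\mathfrak h(0,t^{2/3}w)$ is at most $C+w^2/2$ everywhere and at least $-C$ on $[-1,1]$. Then $t^{-1/3}\mathfrak h(t,0)$, with a deterministic centring, exceeds $s$ with probability between $e^{-c_1s^{3/2}}$ and $e^{-c_2s^{3/2}}$. This holds for $t\ge1$ and $s\ge s_0$, with constants depending only on $C$.

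The increments of $\mathfrak h$ are stationary in space and time. So if $Z(u)=\sum_i\beta_i\mathfrak h(t_i,u)$ with $\sum\beta_i=0$, then

$$
\mathrm{Cov}(Z(0),Z(u))=-\tfrac12\sum_{i,k}\beta_i\beta_k\big(v(|t_i-t_k|,u)-|u|\big).
$$

Integrating with (2.11), we obtain

$$
\lim_{R\to\infty}\frac1R\mathrm{Var}\int_0^RZ(u)\,du=-\frac12\sum_{i,k}\beta_i\beta_kM(|t_i-t_k|).\tag{2.12}
$$

### 2.4. Statement of the main results

**Theorem 2.3.** *Problem (1.2)–(1.3) with $\vartheta_L=1$, $\vartheta_R=0$ has exactly one solution. Its current $\mathcal K(\theta,\tilde\gamma):=j$ is positive and satisfies (1.4). If $\lambda_n>0$ and $\lambda_nn^{3/2}\to0$, then $\kappa_n(\lambda_n)/\sqrt n\to\mathcal K(\theta,\tilde\gamma)$, and $\vartheta_n\to\vartheta$ as distributions on $(0,1)$.*

Write $\hat\psi(k):=\int e^{-iky}\psi(y)dy$. Let $\mathcal M$ be the set of real distributions $\psi\in H^{-1/4}(\mathbb R)$ supported in $[0,1]$ with $\hat\psi(0)=1$.

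**Theorem 2.4.** *Let $\tilde\gamma=1$ and $G\ne0$. There is a symmetric measure $\nu$ such that*

$$
M(t)=2\gamma t+8G^2\int\frac{1-\cos kt}{k^2}\,\nu(dk),\qquad t\ge0,\tag{2.13}
$$

*and $\mathcal K(\theta,1)=\min_{\psi\in\mathcal M}\int|\hat\psi|^2d\nu$. The minimiser is $-\vartheta'$, where $\vartheta$ is extended by $1$ on the left and by $0$ on the right.*

**Theorem 2.5.** *Let $\tilde\gamma=1$ and $\alpha\ne0$. As $\theta\to\infty$, we have $(\alpha^2\theta/4)^{1/3}\mathcal K(\theta,1)\to c_*$, and $\int_0^1y^k\vartheta\,dy\to\int_0^1y^k\vartheta_\infty\,dy$ for every integer $k\ge0$.*

## 3. Proof of Theorem 2.3

Call a sequence of real centred functions $h=h_n\in L^2(\mu)$ *almost stationary* if there are numbers $\vartheta_L^n\to\vartheta_L$ and $\vartheta_R^n\to\vartheta_R$ such that

$$
\mathcal D(h)+\|\partial_{p_0}h-\vartheta_L^np_0\|^2+\|\partial_{p_n}h-\vartheta_R^np_n\|^2\preceq N^{-1},\tag{3.1}
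$$

$$
\big|\langle h,LP\rangle+\tilde\gamma\langle\vartheta_L^n(p_0^2-1)+\vartheta_R^n(p_n^2-1),P\rangle\big|\le o(N^{-2})\|P\|,\qquad P\in\mathcal C.\tag{3.2}
$$

No bound on $\|h\|$ is assumed. The class is invariant under the reflection $x\mapsto n-x$, $p\mapsto-p$. It is also invariant under subtraction of $\vartheta_L^n\bar H$, which lowers both temperatures by $\vartheta^n_L$. When working near the left end, we may therefore assume $\vartheta_L^n=0$.

**Proposition 3.1.** *Every almost stationary sequence has a subsequence along which $N\tilde\gamma(\vartheta_L^n-\langle h,p_0^2\rangle)\to j$ and $\vartheta_n\to\vartheta$ as distributions, for some solution $(\vartheta,W^\pm,j)$ of (1.2)–(1.3).*

The proof occupies Sections 4 and 5. Uniqueness rests on the entropy balance of the limit problem. For a solution put

$$
D:=\tfrac12(W^+-W^-),\qquad k_m:=\frac{1+\rho^m}{1-\rho^m},\qquad E_m:=k_mD_m.
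$$

**Proposition 3.2.** *For every solution, $W_m^\pm\in L^2(0,1;\mathcal H^1)$ and*

$$
j(\vartheta_L-\vartheta_R)=\gamma\sum_\pm\int_0^1|\nabla W^\pm|^2dy+2\sum_{m\ge2}\sum_{y=0,1}\big(D_m(y),E_m(y)\big).\tag{3.3}
$$

*The identity also holds for a sum of two solutions with different values of $\rho$, if each of $j,\vartheta_L,\vartheta_R,W^\pm,D,E$ denotes the corresponding sum.*

*Proof.* *Step 1: regularity.* By (2.9), equations (1.2) and (1.3) hold in the sense of distributions in $u$, and $\partial_yY_m^\pm\in L^2(0,1;\mathcal H^{-1})$. Following $Y^+_m$ from $0$ to $1$ and $Y^-_m$ back, we find $(1-\rho^{2m})Y_m^+(0)\in\mathcal H^{-1}$. Hence $Y_m^\pm\in H^1(0,1;\mathcal H^{-1})$.

A kernel in $\mathcal H^{-1}$ with square integrable gradient is in $\mathcal H^1$, so $W^\pm_m\in L^2(0,1;\mathcal H^1)$. By the Lions–Magenes lemma, $D_m$ for $m\ge2$ and $W^\pm_m$ for $m\ge3$ are continuous on $[0,1]$ in the norm $|\cdot|$.

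*Step 2: high orders.* Let $\mathsf d_m$ be the sum of $\int_0^1d_m\,dy$ over both signs. This sequence is summable. For $m\ge3$ let $\mathsf w_m:=\max_{y,\pm}|W^\pm_m(y)|^2$. By (1.2), (1.3) and (2.8),

$$
\mathsf w_m\le\rho^2\mathsf w_m+2\delta\mathsf w_m+C_\delta m\,\mathsf d_m.
$$

Thus $\mathsf w_m\preceq m\,\mathsf d_m$, and then $\int_0^1|B_m(W_m^\pm,W^\pm_{m+1})|dy\preceq m\,\mathsf d_m$. This tends to zero along a subsequence. For a sum of two solutions, add their sequences $\mathsf d_m$.

*Step 3: the balance at one order.* Let $\Sigma:=\frac12(W^++W^-)$ and $\Xi_m:=2(D_m,\Sigma_m+\vartheta J)$. We have $\partial_yD=\mathcal L\Sigma$ and $\partial_y(\Sigma+\vartheta J)=\mathcal LD$. Mollify in $y$ and differentiate the product. The term $\vartheta(\partial_yD,J)$ vanishes, because $(D,J)=j/2$ is constant. The remaining terms converge in $L^1_{\rm loc}$, so

$$
\Xi_m'=\sum_\pm(\mathcal LW^\pm,W_m^\pm)\in L^1(0,1).
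$$

By (1.3), the function $Z:=\Sigma_m+(\vartheta-\vartheta_L)J_m+E_m\in H^1(0,1;\mathcal H^{-1})$ vanishes at $0$. Hence $|(D_m,Z)(y)|\preceq\sqrt y\,|D_m(y)|_{\mathcal H^1}$. The right-hand side has essential lower limit zero at $y=0$. Therefore

$$
\Xi_m(0)=1_{m=2}\,j\vartheta_L-2(D_m,E_m)(0),\qquad\Xi_m(1)=1_{m=2}\,j\vartheta_R+2(D_m,E_m)(1),
$$

the second identity being proved in the same way. Sum over the orders up to $m$, use (2.7), and let $m\to\infty$ along the subsequence of Step 2. For one solution the terms of the boundary series are non-negative, so it converges. For a sum it then converges absolutely, by the Cauchy–Schwarz inequality. ∎

We can now prove Theorem 2.3. If $j(\vartheta_L-\vartheta_R)\le0$, then (3.3) gives $W^\pm=0$, and (1.2)–(1.3) give $j=0$ and $\vartheta\equiv\vartheta_L=\vartheta_R$. This proves uniqueness and the positivity of $\mathcal K$.

Let $h$ be as in (2.3) with $\lambda=\lambda_n$, and put $j_n:=\kappa_n(\lambda_n)/N$. By (2.4), the function $h':=h/\max(1,\sqrt{j_n})$ satisfies (3.1), with left temperature $1/\max(1,\sqrt{j_n})$. It also satisfies

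$$
\lambda_n\|h'\|\le\sqrt{\lambda_n/N}=o(N^{-2}),
$$

which gives (3.2). The current of $h'$ in Proposition 3.1 is $\min(j_n,\sqrt{j_n})$. So every subsequence of $(j_n)$ has a convergent subsequence, and $(j_n)$ is bounded. Hence $h$ itself is almost stationary. Proposition 3.1 and uniqueness give existence and convergence.

To prove (1.4), let $j,D$ correspond to $\rho$, and $j_0,D^0$ to $\rho=0$. Apply (3.3) to $s$ times the first solution plus the second. We use

$$
(sD_m+D_m^0,\,sk_mD_m+D_m^0)\ge-\tfrac14s^2(k_m-1)^2|D_m|^2,\qquad\frac{(k_m-1)^2}{4k_m}\le\frac{\rho^4}{1-\rho^4},
$$

and then (3.3) for the first solution alone. The result is

$$
(sj+j_0)(s+1)\ge-\frac{\rho^4}{1-\rho^4}\,s^2j,\qquad s\in\mathbb R.
$$

The discriminant gives $|j-j_0|\le\rho^2(j+j_0)$, which is (1.4). ∎

## 4. Estimates of the correlations

### 4.1. Decomposition by degree

Let $Q_xg:=g-\int g\,d\mu(\omega_x)$. A centred $g\in L^2(\mu)$ is the orthogonal sum of its components

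$$
g_I:=\prod_{x\in I}Q_x\prod_{x\notin I}(1-Q_x)g,\qquad\emptyset\ne I\subset\Lambda.
$$

We call $I$ *close* if it contains two sites within a distance that is fixed independently of $n$. Let $\Pi_d$ be the orthogonal projection onto the span of products of at most $d$ one-site polynomials, each of degree at most $d$. It commutes with the $Q_x$ and with the exchanges.

Fix $m$ types and centred one-site polynomials $w_1,\dots,w_m$ of norm $1$. For distinct sites of these types put $K(x):=\langle h,\prod_iw_i(\omega_{x_i})\rangle$. With $h^{(m)}:=\sum_{|I|=m}h_I$, Bessel's inequality gives

$$
\sum_{x'}\sum_{x}|K(\pi_{x',x'+1}x)-K(x)|^2\le m!\,\mathcal D(h^{(m)}),\qquad\sum_m\mathcal D(h^{(m)})=\mathcal D(h).\tag{4.1}
$$

If $w_i$ depends only on the type, the left-hand side may also be summed over the types.

At a tuple with repeated entries, give $K$ its value at a nearest tuple of distinct sites of the same types. Then interpolate multilinearly. We call the result the *correlation function* of $w_1,\dots,w_m$. Tuples at bounded distance are connected by a bounded number of exchanges, so $\int|\nabla K|^2\le C_m\mathcal D(h)$.

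**Lemma 4.1.** *For $g$ in the range of $\Pi_d$,*

$$
\max_x\|Q_xg\|^2+\sum_x\max_{x'\ne x}\|Q_xQ_{x'}g\|^2\le C_d\big(n^{-1}\|g\|^2+\|g\|\,\mathcal D(g)^{1/2}\big).\tag{4.2}
$$

*Proof.* A real sequence of length $\ell$ satisfies

$$
\max v_i^2\le\ell^{-1}\sum v_i^2+2\Big(\sum v_i^2\Big)^{1/2}\Big(\sum(v_{i+1}-v_i)^2\Big)^{1/2}.
$$

Apply this to $\|Q_xQ_{x'}g\|$, with $x'\neq x$ running over the sites of one type. The values at consecutive sites $x',x''$ differ by at most $\|Q_x(g\circ\pi_{x',x''}-g)\|$. The transposition $\pi_{x',x''}$ is a single exchange, except when $\{x',x''\}=\{x\pm1\}$, where it is a product of three. Sum over $x$, using $\sum_x\|Q_xg'\|^2\le d\|g'\|^2$ on the range of $\Pi_d$. The first term in (4.2) is bounded in the same way. ∎

### 4.2. Absence of diffusive modes

A diffusive Poincaré inequality would give $\|h\|\preceq n\mathcal D(h)^{1/2}\preceq N^{3/2}$. The errors in Section 5 would then be of order one. We need the following improvement.

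**Proposition 4.2.** *If $h$ is almost stationary, then $\|\Pi_dh\|=o(N^{3/2})$ for every $d$.*

*Proof.* Let $\mathsf h:=N^{-3/2}h$, so that $\mathcal D(\mathsf h)\preceq n^{-2}$. Take the $w_i$ among the orthonormal polynomials of the one-site measures, which converge to the normalised Hermite polynomials. Let $K$ be their correlation function for $\mathsf h$. The functions $\mathsf K(y):=n^{m/2}K(ny)$ have gradients bounded in $L^2([0,1]^m)$. By Rellich's theorem, it suffices to show that they are bounded in $H^1$ and that all their weak limits vanish.

For a local polynomial $w$, with translates $\tau_xw$, and for $f\in C_c^\infty(0,1)$, put

$$
\mathsf Y(w,f):=n^{-1/2}\sum_{x\in\mathbb Z}f(x/n)\,\tau_x\bar w.
$$

Below, $f_1,\dots,f_m$ have disjoint supports, so $L$ acts on $\prod_i\mathsf Y(w_i,f_i)$ by the Leibniz rule. Write $P:=\prod_{i\ge2}\mathsf Y(w_i,f_i)$. Then $\|P\|+\|LP\|\preceq1$.

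*Step 1: boundary values.* Assume $\vartheta_L^n=0$; this changes $\mathsf h$ by $O(N^{-1/2})$. The Gaussian Poincaré inequality and (3.1) give $\|Q_0\mathsf h\|\preceq1/n$. We claim that

$$
|\langle\mathsf h,w_1(\omega_x)P\rangle|\preceq1/n,\qquad x\in\{0,\tfrac12\}.\tag{4.3}
$$

This is clear for $x=0$. For $x=\frac12$ let

$$
\Phi(r):=e^{V(r)}\int_r^\infty w_1e^{-V}=-e^{V(r)}\int_{-\infty}^rw_1e^{-V},
$$

so that $V'\Phi-\Phi'=w_1$. Since $rV'(r)\ge c_0r^2$, the function $\Phi$ and its derivatives are polynomially bounded, uniformly in $n$. We have

$$
A\big(\Phi(r_{1/2})p_0\big)=w_1(r_{1/2})+\Phi'(r_{1/2})(p_0p_1-p_0^2+1).
$$

Hence $L(\Phi(r_{1/2})p_0P)-w_1(r_{1/2})P$ is a sum of terms $Q_0g$, $\nabla_0g$, $\nabla_{1/2}g$ with $\|g\|\preceq1$. Now (3.1) and (3.2) give (4.3).

By (4.3), $\int\mathsf K(0,y_2,\dots,y_m)\prod_{i\ge2}f_i(y_i)\,dy_i=O(n^{-1/2})(1+\|\mathsf K\|_{H^1})$. So $\mathsf K$ is bounded in $H^1$, and $\|\Pi_d\mathsf h\|\preceq1$ for each $d$. Pass to a subsequence along which all the functions $\mathsf K$ converge weakly. By symmetry and reflection, their limits belong to $H^1_0([0,1]^m)$.

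*Step 2: only conserved quantities remain.* By Lemma 4.1, the close components of $\Pi_d\mathsf h$ have total norm $O(n^{-1/2})$. Thus $\lim\langle\mathsf h,\prod_i\mathsf Y(w_i,f_i)\rangle$ depends only on the one-site components of the local polynomials $w_i$, computed at $\varepsilon=0$. If $w_1$ has none, the Leibniz rule and (3.2) give $\langle\mathsf h,\mathsf Y(Lw_1,f_1)P\rangle\to0$.

Take $w_1=\mathrm{He}_{k-1}(\omega_x)\,\omega_{x+1/2}$, where $\mathrm{He}_k$ is the Hermite polynomial. At $\varepsilon=0$, the one-site part of $Lw_1$ is $-\mathrm{He}_k(\omega_x)$ for $k\ge3$, and $\omega_{x+1/2}^2-\omega_x^2$ for $k=2$. It therefore remains to consider the case where each $w_i$ is one of $p-r$, $p+r$ and $e:=p^2/2+V(r)$.

*Step 3: sound.* These three quantities are conserved, so $nL\mathsf Y(w,f)=\mathsf Y(j_w,f')+O(1/n)$, with

$$
j_p=-V'(r),\qquad j_r=-p,\qquad j_e=-pV'(r).
$$

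At $\varepsilon=0$, the one-site part of $j_w$ is $s\,w$, with $s=1,-1,0$ respectively. By (3.2), the corresponding limit satisfies $\sum_is_i\partial_i\mathsf K=0$ off the diagonals, hence a.e. Since $\mathsf K\in H_0^1$, it vanishes unless all $s_i=0$.

*Step 4: heat.* Let all $w_i=e$. Take an even $\varphi\in C_c^\infty(\mathbb R)$ equal to $1$ near $0$, and a large fixed $\ell$. Put $U(x,x'):=f_1(x/n)\varphi((x'-x)/\ell)$ and

$$
Z:=n^{-1/2}\sum_{x\in\mathbb Z}\sum_{x'\in\mathbb Z+1/2}U(x,x')\,p_x\bar r_{x'}.
$$

By (3.2), $n\langle\mathsf h,L(ZP)\rangle\to0$. The function $nZLP$ is $O(1)$ and has only close components, so its contribution vanishes. Since $\limsup_n\mathcal D(Z)\preceq1/\ell$, the contribution of $nP\,SZ$ is $O(\ell^{-1/2})$.

Let $\delta_1,\delta_2$ be the centred differences of unit step. Summation by parts gives

$$
AZ=-n^{-1/2}\Big(\sum_{x,x'\in\mathbb Z+1/2}\delta_1U\;\xi_x\bar r_{x'}+\sum_{x,x'\in\mathbb Z}\delta_2U\;p_xp_{x'}\Big).
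$$

The diagonal terms of $nAZ$ add up to $-\mathsf Y(V'(r)\bar r,f_1')+o(1)$. Off the diagonal, $\delta_1U$ and $\delta_2U$ are antisymmetric up to $O(1/n)$, and the error produces only close components.

The antisymmetric part cancels in the second sum. In the first it multiplies $\xi_x\bar r_{x'}-\xi_{x'}\bar r_x$, which is $O(\varepsilon)$ and odd under $\pi_{x,x'}$. Its contribution is therefore at most $C_\ell\,\varepsilon\,n\mathcal D(\mathsf h)^{1/2}\to0$.

By Step 2, $V'(r)\bar r$ may be replaced by $e$. Letting $\ell\to\infty$ we get $\partial_1\mathsf K=0$, so $\mathsf K=0$. ∎

Write $\Pi_dh=h_1+h_2$, where $h_1$ collects the components with $|I|=1$. For $R\in L^2(\mu)$ let $R^{\rm cl}$ be the sum of its close components, and put

$$
\|R\|_*:=\|R-R^{\rm cl}\|+N^{-1/2}\|R^{\rm cl}\|.
$$

**Corollary 4.3.** *We have*

$$
\max_x\|Q_x\Pi_dh\|=o(N^{1/2}).\tag{4.4}
$$

*If $R_z$ depends only on the sites within distance $CN$ of $|z|$, then*

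$$
\frac1n\int_{-n}^n|\langle h_2,R_z\rangle|\,dz\le o(N^{1/2})\Big(\frac1n\int_{-n}^n\|R_z\|_*^2\,dz\Big)^{1/2}.\tag{4.5}
$$

*Proof.* For $g=\Pi_dh$, the right-hand side of (4.2) is $o(N)$. This gives (4.4). It also shows that $\sum_I\|(h_2)_I\|^2$ is $o(N)$ over close sets and $o(N^2)$ over sets of diameter at most $2CN$. Each set is involved in $R_z$ for a fraction $O(1/N)$ of the values of $z$. The Cauchy–Schwarz inequality gives (4.5). ∎

## 5. Proof of Proposition 3.1

### 5.1. Correlations on the scale $N$

Let $\zeta_x^\pm:=\pm p_x$ at integer sites and $\zeta^\pm_x:=-V'(r_x)/\|V'\|$ at half-integer sites. For $m\ge2$ and a vector of types $\sigma\in\{0,\frac12\}^m$, let $K^{\pm,\sigma}$ be the correlation function of the $\zeta^\pm$. Put

$$
W^{\pm,\sigma}_{m,n}(y,u):=(2N)^{m/2}K^{\pm,\sigma}(ny\pm Nu_1,\dots,ny\pm Nu_m).
$$

Omitting $\sigma$ means averaging over the $2^m$ vectors of types. Let $u$ range over a fixed ball, and let $y$ stay at distance $C/N$ from $0$ and $1$. By (4.1) and the proof of Corollary 4.3,

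$$
\|\nabla_uW^{\pm,\sigma}_{m,n}\|_{L^2(dy\,du)}\preceq1,\qquad\|W^{\pm,\sigma}_{m,n}\|_{L^2(dy\,du)}=o(N^{1/2}).\tag{5.1}
$$

Subtract from $W^{\pm,\sigma}_{m,n}$ its mean $\mathsf c^{\pm,\sigma}_{m,n}(y)$ over the unit cube. Along a subsequence, the differences converge weakly, locally in $y$, to functions $\mathring W_m^{\pm,\sigma}\in L^2(0,1;H^1_{\rm loc})$. These are shift invariant, because $\sum_i\partial_iW^{\pm,\sigma}_{m,n}=\pm N^{-1}\partial_yW^{\pm,\sigma}_{m,n}$.

Away from the diagonals, the interpolation does not increase the Dirichlet sum in (4.1). By lower semicontinuity,

$$
\sum_m2^{-m}\sum_\sigma\int_0^1|\nabla\mathring W^{\pm,\sigma}_m|^2dy\le\liminf_n N\mathcal D(h)<\infty.
$$

We shall replace lattice sums of correlations against smooth functions by integrals over $\mathbb R^m$ or over the hyperplane $u_1=u_2$. Tuples with a repeated entry form a fraction $O(1/N)$ of such a sum, and bounded lattice displacements are controlled by the gradient. So the error is $O(N^{-1/2})$ times the local $H^1$ norm, and it vanishes by (5.1).

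The next lemma says that waves moving in opposite directions are uncorrelated.

**Lemma 5.1.** *The average of $\mathring W_m^{\pm,\sigma}$ over any single $\sigma_i$ equals $\mathring W^\pm_m$.*

*Proof.* By reflection, consider the sign $+$. For $f_i\in C_c^\infty(\mathbb R)$ with disjoint supports, let

$$
X_i:=N^{-1/2}\sum_{x\in\mathbb Z+\sigma_i}f_i\big(\tfrac{x-z}N\big)(-1)^{2x}\bar\omega_x.
$$

We have $(-1)^{2x}\bar\omega_x=\zeta_x^++O(\varepsilon)$. Also $NLX_i=N^{-1/2}\sum f_i'(\frac{x-z}N)\zeta_x^++O(N^{-1/2})$, where the sum runs over the other type. Use (3.2) with $P=\frac Nn\int\chi(z/n)\prod_iX_i\,dz$ and $\chi\in C_c^\infty(0,1)$, and remove the errors by (4.5). This gives $\sum_i\partial_i\mathring W_m^{+,\sigma^i}=0$ a.e., where $\sigma^i$ is $\sigma$ with the $i$-th type changed.

For $E\subset\{1,\dots,m\}$ let $W^E:=2^{-m}\sum_\sigma\mathring W_m^{+,\sigma}\prod_{i\in E}(-1)^{2\sigma_i}$. Then $(\sum_{i\notin E}\partial_i-\sum_{i\in E}\partial_i)W^E=0$. If $E$ is neither empty nor full, this direction is not parallel to $(1,\dots,1)$. Since $\nabla W^E$ is square integrable modulo shifts, it must vanish. As $W^E$ has mean zero on the unit cube, $W^E=0$. The contribution of the full set disappears on averaging over one $\sigma_i$. ∎

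### 5.2. Test functions

Define the sound speed $c>0$ and a number $b$ by

$$
c^2\mathrm{Var}(r)-cb\,\mathrm{Cov}(r,V)=1,\qquad c^2\,\mathrm{Cov}(r,V)=cb\big(\mathrm{Var}(V)+\tfrac12\big).\tag{5.2}
$$

Integration by parts gives $\langle V'\rangle=\langle V'V\rangle=0$ and $\langle V'r\rangle=1$. With (2.1), this yields $c=1+O(\varepsilon^2)$ and $b=-\alpha\varepsilon/2+O(\varepsilon^2)$. In particular $b\sqrt{N/8}\to G$. Put

$$
\begin{aligned}
\phi_x^\pm&:=\pm p_x+b\bar e_x,&\mathfrak u_x&:=-cb\,\bar e_x&&\text{at integer sites},\\
\phi_x^\pm&:=-c\bar r_x+b\bar e_x,&\mathfrak u_x&:=-\xi_x+c^2\bar r_x-cb\,\bar e_x&&\text{at half-integer sites}.
\end{aligned}
$$

For a function $a$ vanishing near $n$, summation by parts gives

$$
\begin{aligned}
A\sum_xa(x)\phi_x^\pm={}&\pm\sum_x\big(a(x+\tfrac12)-a(x-\tfrac12)\big)(c\phi_x^\pm+\mathfrak u_x)\\
&-b\sum_x\big(a(x+\tfrac12)-a(x)\big)\xi_x\xi_{x+1/2}+c\,a(-\tfrac12)\,p_0.
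\end{aligned}\tag{5.3}
$$

The terms $\mathfrak u_x$ require a corrector. At a half-integer site, $\mathfrak u=\frac b2(r^2-1)+O(\varepsilon^2)$. The map $\Phi\mapsto r\Phi-\Phi'$ is onto the polynomials modulo constants. Using it twice, we find a polynomial $\Phi=\frac b2r+O(\varepsilon^2)$ of bounded degree with

$$
V'\Phi-\Phi'=\mathfrak u+O(\varepsilon^3).
$$

No constant is left over, because $V'\Phi-\Phi'$ and $\mathfrak u$ are centred. Pairing with $r$ and with $V$, and using (5.2), we get $\langle\Phi\rangle=O(\varepsilon^3)$ and $\langle\Phi'\rangle=cb/2+O(\varepsilon^3)$.

For half-integer $x$ put $\mathfrak g_x:=\Phi(r_x)p_{x+1/2}$. With $\zeta:=\zeta^+$,

$$
\begin{aligned}
\mathfrak u_x+\mathfrak u_{x+1/2}+A\mathfrak g_x&=\Phi(r_x)\xi_{x+1}-\Phi'(r_x)p_{x-1/2}p_{x+1/2}+\big(\Phi'(r_x)-\tfrac{cb}2\big)(p^2_{x+1/2}-1)+O(\varepsilon^3)\\
&=\tfrac b2\big(\zeta_x\zeta_{x+1}-\zeta_{x-1/2}\zeta_{x+1/2}\big)+\varepsilon^2\mathfrak r_x+O(\varepsilon^3).
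\end{aligned}\tag{5.4}
$$

Here $\mathfrak r_x=O(1)$ is a sum of products of centred polynomials at two or three distinct sites.

Assume $\vartheta_L^n=0$. Fix $m\ge2$, a real $f\in C_c^\infty(\mathbb R)$, and $\chi\in C_c^\infty(-1,1)$ constant near $0$. For $z\in\mathbb R$ and complex $|s|\le1$, consider the wave and its reflection

$$
a^+(x):=\frac s{\sqrt{2N}}f\Big(\frac{x-z}N\Big),\qquad a^-(x):=\rho\,a^+(-x),\qquad v^\pm:=(a^+)'\pm(a^-)'.
$$

Let $F:=\prod_xF_x$, where $F_x$ is $\exp(a^+(x)\phi_x^++a^-(x)\phi^-_x)$ divided by its mean. Then $F=O(1)$. Write $\tilde g:=g-\langle Fg\rangle$. For functions $w_x=O(1)$ depending on the sites near $x$, and for sums over $O(N)$ sites,

$$
F\sum_x\beta_x\tilde w_x=O\big(N^{1/2}\max|\beta_x|\big).\tag{5.5}
$$

Indeed, $\tilde w_x=\bar w_x+O(N^{-1/2})$, and the $\bar w_x$ have a finite range of dependence.

If each $w_x$ is a product of centred polynomials at two or more distinct sites, then moreover

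$$
\Big\|F\sum_x\beta_x\tilde w_x\Big\|_*\preceq\max|\beta_x|.\tag{5.6}
$$

To see this, write each factor as $g=\tilde g+\langle Fg\rangle$, where $\langle Fg\rangle=O(N^{-1/2})$. For a function $g$ of $\omega_x$, the product $F_x\tilde g$ is centred. So terms with two or more factors $\tilde g$ have only close components. Terms with one such factor carry an extra $N^{-1/2}$.

Our test function is

$$
\Psi:=F(1+\mathcal G),\qquad\mathcal G:=\sum_{x\in\mathbb Z+1/2,\ x>2}v^-(x)\,\tilde{\mathfrak g}_x=O(N^{-3/2}).
$$

We compute $(A+\tilde\gamma S_0)F$ from (5.3). It has mean zero, so each of its terms may be given a tilde. The terms containing $\phi^\pm$ add up to $-c\,\partial_zF$, apart from a discretisation error. Thus

$$
L\Psi=-c\,\partial_zF+\gamma SF+\mathcal N+F\tilde{\mathfrak b}+O(N^{-3}),\tag{5.7}
$$

where

$$
\mathcal N:=F\sum_x\Big\{v^-(x)\,\mathfrak u_x-\tfrac b2v^+(x+\tfrac14)\,\xi_x\xi_{x+1/2}\Big\}^{\sim}+L(F\mathcal G),
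$$

$$
\mathfrak b:=c\,(a^++a^-)(-\tfrac12)\,p_0+\tilde\gamma\frac{S_0F_0}{F_0}=\big(1+\rho-\tilde\gamma(1-\rho)\big)a^+(0)\,p_0+O(N^{-1}).
$$

The definition of $\rho$ makes the last bracket vanish, so $\mathfrak b=O(N^{-1})$.

Let $[\,\cdot\,]$ denote the coefficient of $s^m$. By Cauchy's formula, bounds uniform in $s$ pass to it. The function $[\Psi]$ is a centred polynomial of bounded degree, so in $\langle h,L[\Psi]\rangle$ we may replace $h$ by $\Pi_dh$ for a large fixed $d$.

For centred $R_z$ as in Corollary 4.3, independence gives $\|\int\chi(z/n)R_zdz\|\preceq N^{3/2}\sup_z\|R_z\|$. Therefore (3.2) implies $\int\chi(z/n)\langle h,L[\Psi]\rangle dz\to0$. By the same bound and Proposition 4.2, the error in (5.7) contributes $o(1)$. The term $F\tilde{\mathfrak b}=Q_0(F\tilde{\mathfrak b})$ vanishes for $|z|>CN$, so it contributes $O(\|Q_0h\|)=o(1)$. We arrive at

$$
\frac cn\int\chi'(z/n)\langle h_1+h_2,[F]\rangle\,dz+\int\chi(z/n)\langle h_1+h_2,[\gamma SF+\mathcal N]\rangle\,dz\to0.\tag{5.8}
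$$

### 5.3. The contribution of $h_1$

Write $h_1=\sum_xg_x(\omega_x)$. By (4.4), $\mathsf g:=\max_x\|g_x\|=o(N^{1/2})$, so $\varepsilon\mathsf g\to0$. Each site is involved for a set of $z$ of measure $O(N)$. If $x>CN$, then for each $z$ at most one of $a^\pm$ is non-zero near $x$.

The quantity $\langle g_x,[SF]\rangle$ is the discrete Laplacian of a homogeneous polynomial of degree $m$ in $a^\pm$, with coefficients $O(\mathsf g)$. It is $O(\mathsf gN^{-3})$, except at $x=0,\frac12$, where it is $O(\mathsf gN^{-2})$. So the sites $x\le CN$ contribute $O(\mathsf g/N)$ to (5.8). For the other sites the Laplacian can be moved onto $\chi(z/n)$, and they contribute $O(\mathsf g/n)$.

Next, $\langle g_x,L(F\tilde{\mathfrak g}_{x'})\rangle=\langle L^*g_x,F\tilde{\mathfrak g}_{x'}\rangle$ vanishes unless $|x-x'|\le2$. Hence $\langle g_x,[\mathcal N]\rangle$ is a sum of a bounded number of terms. Each is a coefficient $O(\varepsilon\mathsf g)$, independent of $z$, times one value of $(a^\pm)'$ and $m-1$ values of $a^\pm$ at points near $x$. The sites $x\le CN$ therefore contribute $O(\varepsilon\mathsf g)$.

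For the other sites, moving all the points to $x$ costs $O(\varepsilon\mathsf gN^{-3})$, and so $O(\varepsilon\mathsf g)$ in total. What remains is a multiple of $\partial_z(a^\pm(x)^m)$. After integration by parts in $z$, it also contributes $O(\varepsilon\mathsf g)$.

Thus $h_1$ matters only in the first integral of (5.8). There $\langle g_x,[F]\rangle=O(\mathsf gN^{-m/2})$, which contributes $o(1)$ for $m\ge3$. For $m=2$ we use that $(\phi_x^\pm)^2=2e_x+O(\varepsilon)$. The contribution of $h_1$ to (5.8) is therefore

$$
1_{m=2}\,\frac12\int f^2du\int_0^1\big(\chi'(y)+\rho^2\chi'(-y)\big)\vartheta_n(y)\,dy+o(1).\tag{5.9}
$$

### 5.4. The contribution of $h_2$

Call a family $R_z$ *negligible* if $\frac1n\int\chi(z/n)\langle h_2,[R_z]\rangle dz\to0$. By (4.5), it suffices that $\|R_z\|_*\preceq N^{-1/2}$ for $|z|>CN$ and $\|R_z\|_*\preceq1$ for $|z|\le CN$. We claim that, modulo negligible families,

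$$
\begin{aligned}
nSF&\equiv nF\sum_\pm\sum_x(a^\pm)''(x)\,\tilde\phi_x^\pm,\\
n\mathcal N&\equiv\frac{nb}2F\sum_{x\in\mathbb Z+1/2}\Big\{v^-(x)\big(\zeta_x\zeta_{x+1}-\zeta_{x-1/2}\zeta_{x+1/2}\big)+v^+(x)\,\zeta_x\big(\zeta_{x-1/2}+\zeta_{x+1/2}\big)\Big\}^\sim.
\end{aligned}\tag{5.10}
$$

For the first line, note that

$$
SF=F\sum_x\Big\{\exp\sum_\pm\big(a^\pm(x+1)-a^\pm(x)\big)(\phi_x^\pm-\phi^\pm_{x+1})\Big\}^\sim.
$$

Expand the exponential to first order. The remainders are $O(N^{-3})$, so they are negligible by (5.5). Summation by parts leaves terms $O(N^{-3/2})F\tilde\phi_x^\pm$ at $x=0,\frac12$, for $|z|\le CN$. They contribute $O(N^{-1/2}\|Q_x\Pi_dh\|)=o(1)$, by (4.4).

For the second line, write

$$
L(F\mathcal G)=F\,A\mathcal G+\mathcal G\,(A+\tilde\gamma S_0)F+\gamma S(F\mathcal G).
$$

Since $(A+\tilde\gamma S_0)F=O(N^{-1})$, the midd$\vphantom{}$le term is $O(N^{-5/2})$. So is its mean, which equals $-\langle F A\mathcal G\rangle$. We may therefore drop the middle term and give $A\mathcal G$ a tilde.

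Next, $\nabla_x(F\mathcal G)=O(N^{-2})$, so $\mathcal D(\int\chi(z/n)[F\mathcal G]dz)\preceq1$. The last term thus contributes $O(\mathcal D(h)^{1/2})=o(1)$.

By (5.5), moving the arguments of $v^\pm$ by bounded amounts changes $n\mathcal N$ by $O(N^{-1/2})$. The finitely many terms near the left end are $O(1)$ and vanish for $|z|>CN$. Finally, insert (5.4), using $nv^\pm=O(N^{1/2})$. The error $O(\varepsilon^3)$ is negligible by (5.5). The error $\varepsilon^2\mathfrak r_x$ is negligible by (5.6), and so is the replacement of $-\xi_x\xi_{x\pm1/2}$ by $\zeta_x\zeta_{x\pm1/2}$. This proves (5.10).

Both right-hand sides of (5.10) are bounded in $\|\cdot\|_*$, so the range $|z|\le CN$ may be discarded. For $z>CN$ we have $a^-=0$ on $\Lambda$, and $v^\pm=a'$ with $a:=a^+$. Moreover,

$$
F_x=1+a(x)\zeta_x+O(N^{-1}),\qquad F_x\tilde\phi^+_x,\ F_x\tilde\zeta_x=\zeta_x+O(N^{-1/2}),\qquad\langle F\zeta_x\rangle=a(x)+O(N^{-1}),
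$$

$$
(\zeta_x\zeta_{x'})^\sim=\tilde\zeta_x\tilde\zeta_{x'}+\langle F\zeta_x\rangle\tilde\zeta_{x'}+\langle F\zeta_{x'}\rangle\tilde\zeta_x.
$$

Expand $F=\prod_x(1+(F_x-1))$ in (5.10) and in the first integral of (5.8). Only components with $|I|\le d$ matter. Replacing each factor by its leading term changes these expressions by $O(N^{-1/2})$ in $\|\cdot\|_*$, which is negligible. The leading terms are homogeneous in $s$, and their pairings with $h_2$ are Riemann sums of the correlations.

Put $y=z/n$. Up to negligible errors, $\langle h_2,[F]\rangle$ and $n\langle h_2,[SF]\rangle$ become

$$
\frac1{m!}\int_{\mathbb R^m}W^+_{m,n}\,f^{\otimes m}\qquad\text{and}\qquad\frac1{(m-1)!}\int_{\mathbb R^m}W^+_{m,n}\,f''\otimes f^{\otimes(m-1)}.
$$

Each of the four products in (5.10) gives $\pm\frac12b\sqrt{N/8}$ times

$$
\frac1{(m-1)!}\int_{\mathbb R^m}W_{m+1}(u_1,u_1,u_2,\dots,u_m)\,f'\otimes f^{\otimes(m-1)}+\frac{1_{m\ge3}}{(m-2)!}\int_{\mathbb R^{m-1}}W_{m-1}\,(f^2)'\otimes f^{\otimes(m-2)}.
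$$

Here $W_{m\pm1}$ stands for an average of the functions $W^{+,\sigma}_{m\pm1,n}$ in which the type of every variable paired with a factor $f$ is averaged. There is always at least one such variable.

The functions $f'$, $f''$ and $(f^2)'$ have integral zero. So the constants $\mathsf c$ drop out of the terms that contain them, and these terms converge. By Lemma 5.1, the four products have the same limit apart from their signs, which add up to $2$.

Let $U:=\int f^{\otimes m}(\cdot+(t,\dots,t))\,dt$. Then $(J,U)=1_{m=2}\frac12\int f^2$. Integrate the last term above by parts and compare with (2.6). We find that the range $z>0$ contributes $\int_0^1\chi\,(\mathcal L\mathring W^+,U)\,dy+o(1)$ to the second integral of (5.8).

For $z<-CN$, the substitution $x\mapsto-x$, $p\mapsto-p$ gives the same computation, with $\rho f$ in place of $f$ and $W^-$ in place of $W^+$.

### 5.5. The end of the proof

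Put

$$
X_n^\pm(y):=\frac1{m!}\int_{\mathbb R^m}W^\pm_{m,n}f^{\otimes m}+\vartheta_n(y)(J,U).
$$

We have shown that the left-hand side of (2.9) tends to zero when $(W^\pm+\vartheta J,U)$ is replaced by $X_n^\pm$ and $\mathcal LW^\pm$ by $\mathcal L\mathring W^\pm$. This was done for $\chi_+(y)=\chi(y)$ and $\chi_-(y)=\rho^m\chi(-y)$. Undoing the subtraction of $\vartheta_L^n\bar H$ produces the term with $\vartheta_L$. By reflection and a partition of unity, the statement holds for all pairs $\chi_\pm$ in Definition 2.2.

Since $|\rho|<1$, the derivatives $\chi_\pm'\in C_c^\infty(0,1)$ can be prescribed arbitrarily. So the $X_n^\pm$ converge as distributions, and the limits have derivatives in $L^2(0,1)$. Taking $m=2$ and $\int f=0$, we see that $\vartheta_n$ converges to some $\vartheta\in L^2(0,1)$. Taking $\int f\ne0$, we then see that $\mathsf c^\pm_{m,n}$ converges to some $\mathsf c_m^\pm\in L^2(0,1)$.

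The kernels $W_m^\pm:=\mathring W_m^\pm+\mathsf c_m^\pm$ satisfy (2.9) for our $U$. By polarisation and density, they satisfy it for all test kernels.

It remains to identify the current. Apply (3.2) to $P=\sum_x\varphi(x/n)\bar e_x$, where $\varphi$ is smooth, constant near $0$, and zero near $1$. Here $\|P\|\preceq N$, and $\langle h,SP\rangle=o(1/N)$ by (4.4). Hence

$$
\varphi(0)\,N\tilde\gamma\big(\vartheta_L^n-\langle h,p_0^2\rangle\big)=N\sum_{x\in\Lambda}\Big(\varphi\big(\tfrac{x+1/2}n\big)-\varphi\big(\tfrac xn\big)\Big)\langle h,\xi_x\xi_{x+1/2}\rangle+o(1).
$$

The right-hand side equals $-\frac12\int\varphi'(y)\,(W^+_{2,n}-W^-_{2,n})(y,0)\,dy+o(1)$. The value at $u=0$ may be replaced by the average over a unit segment of the diagonal, since this amounts to shifting $y$ by $O(1/N)$. By the trace theorem, the limit is $-\int\varphi'\,(W^+-W^-,J)\,dy$.

Taking $\varphi(0)=0$ shows that $(W^+-W^-,J)$ is a constant $j$. Taking $\varphi(0)=1$ gives the convergence of the current to $j$. ∎

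## 6. Proof of Theorem 2.4

### 6.1. The resolvent of $\mathcal L$

For $q\in\mathbb R$ we also consider kernels of *momentum* $q$, for which $W(u+(s,\dots,s))=e^{iqs}W(u)$. The definitions and bounds of Section 2.2 apply to them unchanged.

**Lemma 6.1.** *For $\mathrm{Re}\,\lambda>0$ there is a unique sequence $W^{\lambda,q}$ of momentum $q$ with $|W|+|\nabla W|<\infty$ and $(\lambda-\mathcal L)W=J$. The function $C(\lambda,q):=(W^{\lambda,q},J)$ is continuous at $q=0$, and*

$$
C(\lambda,0)=\int\frac\lambda{\lambda^2+k^2}\,\nu(dk)
$$

*for a symmetric measure $\nu$. This measure satisfies (2.13) and*

$$
\nu(dk)\succeq(1+k^2)^{-1}dk\ \text{ on }\mathbb R,\qquad\nu(dk)\preceq|k|^{-1/2}dk\ \text{ on }\{|k|>1\}.\tag{6.1}
$$

*Proof.* The equation truncated at a finite order is solvable by the Lax–Milgram lemma and (2.7). A weak limit gives a solution with

$$
\mathrm{Re}\,\lambda\,|W|^2+\gamma|\nabla W|^2\le\mathrm{Re}\,(W,J).\tag{6.2}
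$$

Uniqueness follows from (2.7) and (2.8) with $\delta<\mathrm{Re}\,\lambda$. As a locally bounded limit of analytic functions, $W^{\lambda,q}$ is analytic in $\lambda$. As $q\to0$, every weak local limit of $W^{\lambda,q}$ solves the equation with momentum $0$. Uniqueness and the trace theorem give the continuity of $C$.

Let $q=0$. Test the equation with the kernel $U=(\lambda^*-\gamma\Delta)^{-1}J$ of order $2$. It satisfies $|(J,U)|\preceq|\lambda|^{-1/2}$ and $|U||\nabla U|\preceq|\lambda|^{-1}$. We get $C=(J,U)+B_2(U^*,W_3)$. By Lemma 2.1 and (6.2),

$$
|C|\preceq|\lambda|^{-1/2}(1+|C|^{1/2}),
$$

so $|C|\preceq|\lambda|^{-1/2}$ for $|\lambda|\ge1$.

Next test with a fixed test kernel of order $2$ with $\int U=0$ and $(J,U)=1$. This gives $1\preceq(1+|\lambda|)|\nabla W|$, so $\mathrm{Re}\,C\succeq(1+|\lambda|)^{-2}$. Since $C$ is real for real $\lambda$, the Herglotz theorem gives the representation and (6.1).

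To prove (2.13), fix $\lambda>0$ and a Gaussian function $g$. By (F1), the functional

$$
K\mapsto\int_0^\infty e^{-\lambda t}\,\mathbb E[\eta_0(g)K(\eta_t)]\,dt
$$

is represented by some $\mathsf v=(\mathsf v_m)_{m\ge1}$ with $\|\mathsf v\|_1<\infty$. The martingale property gives $(\lambda-\mathcal L)\mathsf v=g$, with the order $1$ included.

Take the Fourier transform in the direction $(1,\dots,1)$. For a.e. $q$ we obtain a solution of momentum $q$ with finite norm. Its first component is $\hat g(q)\mathsf s(q)e^{iqu}$, where

$$
\mathsf s(q):=\int_0^\infty e^{-\lambda t}\int\cos(qu)\,\mathsf S_t(du)\,dt.
$$

By uniqueness, the components of order $m\ge2$ equal $-2iGq\,\hat g(q)\mathsf s(q)W^{\lambda,q}$. The equation of order $1$ then reads

$$
\big(\lambda+\gamma q^2+4G^2q^2C(\lambda,q)\big)\,\mathsf s(q)=1.
$$

Expanding at $q=0$ gives $\lambda^2\int_0^\infty e^{-\lambda t}M(t)dt=2\gamma+8G^2C(\lambda,0)$. This proves (2.13) for a.e. $t$. By (2.12), $|\sqrt{M(t)}-\sqrt{M(t')}|\le\sqrt{M(|t-t'|)}$, so (2.13) holds for all $t$. ∎

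### 6.2. The integral equation

Let $\rho=0$. Extend $\vartheta$ as in Theorem 2.4, and put $\psi_*:=-\vartheta'$. Extend $W^+$ by zero to $y<0$. Then

$$
\partial_yW^+=\mathcal LW^++\psi_*J\qquad\text{on }(-\infty,1).
$$

Mollify in $y$ on a scale $\delta$. The mollified equation is also solved by

$$
\frac1{2\pi i}\int_{1+i\mathbb R}\Big(\int e^{\lambda(y-y')}\psi^\delta_*(y')dy'\Big)W^{\lambda,0}\,d\lambda,
$$

which vanishes for $y<-\delta$. By (2.7), (2.8) and Gronwall's lemma, the difference of the two solutions satisfies $\sum_{k\le m}|W_k(y)|^2\preceq m\int_{-\delta}^yd_m$ for $y<1-\delta$. It is therefore zero.

The same argument applies to $W^-$. Letting $\delta\to0$ and subtracting, we obtain $j=\hat\nu*\psi_*$ on $(0,1)$. Equivalently,

$$
\int\hat\psi_*\,(\hat\psi)^*\,d\nu=j\int\psi,\qquad\psi\in C_c^\infty(0,1)\ \text{real}.\tag{6.3}
$$

We next show that $\psi_*\in\mathcal M$. Let $\chi\in C_c^\infty(-\infty,1)$, and regard kernels of order $2$ as functions of $u_1-u_2$. With $k$ and $q$ dual to $y$ and $u_1-u_2$,

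$$
\widehat{\chi\vartheta}(k)=\widehat{\chi Y_2^+}(k,q)-\widehat{\chi W_2^+}(k,q).
$$

For $|k|\ge1$, averaging over $|k|^{1/2}\le q\le2|k|^{1/2}$ gives

$$
|k|^{3/2}|\widehat{\chi\vartheta}(k)|^2\preceq\int\Big(\frac{k^2}{1+q^2}|\widehat{\chi Y_2^+}|^2+q^2|\widehat{\chi W_2^+}|^2\Big)dq.
$$

The right-hand side is integrable in $k$, by Step 1 of Proposition 3.2. Together with the reflected argument, this shows that $\vartheta\in H^{3/4}_{\rm loc}(\mathbb R)$, so $\psi_*\in\mathcal M$.

By dilation and mollification, $C_c^\infty(0,1)\cap\mathcal M$ is dense in $\mathcal M$. By (6.1), identity (6.3) extends to all $\psi\in\mathcal M$. Hence

$$
\int|\hat\psi|^2d\nu=j+\int|\hat\psi-\hat\psi_*|^2d\nu,\qquad\psi\in\mathcal M,
$$

which proves the theorem. ∎

## 7. Proof of Theorem 2.5

### 7.1. Scaling

From now on $M$ and $\nu$ refer to the coupling $8G^2=1$, and $\nu'$ is the density of the absolutely continuous part of $\nu$. Put $\nu_\tau(E):=\tau^{2/3}\nu(E/\tau)$.

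The field $\ell^{1/2}\eta(\ell^2t,\ell u)$ solves (2.10) with coupling $G\ell^{1/2}$, and the sign of $G$ does not affect $M$. By Theorem 2.4,

$$
(\alpha^2\theta/4)^{1/3}\mathcal K(\theta,1)=j_\tau:=\min_{\psi\in\mathcal M}\int|\hat\psi|^2d\nu_\tau,\qquad\tau=(\alpha^2\theta/4)^2.
$$

We denote the minimiser $-\vartheta'$ by $\psi_\tau$.

The spatial increments of $\mathfrak h$ are Brownian, so the convergence in (F3) extends to the variances for every $w$. By (2.11), the rescaled measures $\mathsf S_t$ converge weakly to $g''/4$. By (F2), their second moments converge too. After scaling to $8G^2=1$, this reads

$$
M(t)\sim m_{\rm KPZ}\,t^{4/3},\qquad t\to\infty.
$$

Taking Laplace transforms in (2.13), we conclude that

$$
\frac{\nu_\tau(dk)}{1+k^2}\to\frac{\nu_\infty(dk)}{1+k^2}\ \text{ weakly},\qquad\hat\nu_\infty(y)=\tfrac49m_{\rm KPZ}\,|y|^{-2/3}.\tag{7.1}
$$

The measure $\nu_\infty$ is a positive multiple of $|k|^{-1/3}dk$.

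Recall the classical identity for the Riesz equilibrium measure of an interval:

$$
\int_0^1|y-y'|^{-2/3}\big(y'(1-y')\big)^{-1/6}dy'=\frac{\pi}{\cos(\pi/3)}=2\pi,\qquad0<y<1.
$$

As at the end of Section 6, it shows that $\psi_\infty:=-\vartheta_\infty'$ is the unique minimiser of $\int|\hat\psi|^2d\nu_\infty$ on $\mathcal M$, with minimum $c_*$. Approximating $\psi_\infty$ by smooth functions and using (7.1), we get

$$
\limsup_{\tau\to\infty}j_\tau\le c_*.\tag{7.2}
$$

### 7.2. A uniform Szegő condition

Weak convergence does not give the reverse inequality, since $\hat\psi_\tau$ could be very large on gaps of $\nu_\tau$. We exclude this by showing that the future of the total Burgers current cannot be predicted from its past. Write $\log_-:=\max(-\log,0)$.

**Lemma 7.1.** *We have*

$$
\limsup_{\tau\to\infty}\int\frac{\log_-\nu_\tau'}{1+k^2}\,dk<\infty,\qquad\lim_{R\to\infty}\limsup_{\tau\to\infty}\int_{|k|>R}\frac{\log_-\nu_\tau'}{1+k^2}\,dk=0.
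$$

*Proof.* *Step 1: the prediction error.* Let $\mathcal F$ be the past up to time $0$, and put

$$
\mathsf r(u):=\mathbb E\,\mathrm{Cov}\big(\mathfrak h(\tau,0),\mathfrak h(\tau,u)\,|\,\mathcal F\big).
$$

By (F4), $\mathsf r\ge0$. The Brownian initial height satisfies the hypothesis of (F4) with probability at least $1/2$, for a fixed $C$. The upper tail bound at one level and the lower tail bound at a higher level then give $\mathsf r(0)\succeq\tau^{2/3}$ for large $\tau$. Also

$$
2(\mathsf r(0)-\mathsf r(u))\le\mathrm{Var}\big(\mathfrak h(\tau,u)-\mathfrak h(\tau,0)\big)=|u|.
$$

Hence $\int\mathsf r\,du\ge2\mathsf r(0)^2\succeq\tau^{4/3}$.

Apply (2.12) to the sum of $\mathfrak h(\tau,u)-\mathfrak h(0,u)$ and any linear combination of time increments in the past. Conditioning on $\mathcal F$ shows that the left-hand side is at least $\int\mathsf r\,du$. Evaluate the right-hand side by (2.13) and rescale. With $\nu^\circ_\tau:=\nu_\tau+\frac{2\gamma}\pi\tau^{-1/3}dk$, we obtain

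$$
\int|\hat1_{[0,1]}+\hat\psi|^2\,d\nu^\circ_\tau\ge c_3>0\tag{7.3}
$$

for all large $\tau$ and all real step functions $\psi$ supported in $(-\infty,0]$. Since $\nu^\circ_\tau$ is symmetric, the same holds for complex $\psi$. By dominated convergence, it extends to polynomials multiplied by $e^y1_{y<0}$.

*Step 2: passage to the circle.* Let $\sigma_\tau$ be the image of $\nu_\tau^\circ/(1+k^2)$ under $z=(1+ik)/(1-ik)$. By (7.3), the bounded function $\mathsf f:=(1-ik)\hat1_{[0,1]}(k)$ is at distance at least $\sqrt{c_3}$ in $L^2(\sigma_\tau)$ from the polynomials in $z$.

The function $\mathsf f$ is continuous except at $z=-1$. By (7.1), $\sigma_\tau$ converges weakly to a measure with no atom there. So there is a fixed Laurent polynomial within distance $\sqrt{c_3}/2$ of $\mathsf f$ for all large $\tau$.

Let $O_\tau=\sum_io_{\tau,i}z^i$ be the outer function with $|O_\tau|^2=\sigma_\tau'$. It exists because $\sigma_\tau'$ is bounded below. By the Szegő–Kolmogorov formula [11, Chapter XII], the squared distance of $z^{-l}$ from the polynomials is $\sum_{i<l}|o_{\tau,i}|^2$.

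Suppose that $O_\tau(0)\to0$ along a sequence. The functions $O_\tau$ are bounded in $H^2$ and have no zeros. By Hurwitz's theorem they tend to zero locally uniformly, so all these distances tend to zero. This contradicts (7.3).

Thus $\int\log\sigma'_\tau=\log|O_\tau(0)|^2$ is bounded below for large $\tau$. Since $\int\log_+\sigma_\tau'$ is bounded, so is $\int\log_-\sigma'_\tau$.

*Step 3: conclusion.* By (6.1), $(\nu_\tau^\circ)'\preceq(1+k^2)\nu_\tau'$ for $\tau\ge1$. This proves the first assertion. Since $\nu_\tau'(k)=R^{-1/3}\nu'_{\tau/R}(k/R)$, the first assertion shows that the upper limit in the second is $O(R^{-1}\log R)$. ∎

### 7.3. The end of the proof

Let $F_\tau(z):=e^{iz/2}\hat\psi_\tau(z)$. This is the Fourier transform of a distribution supported in $[-\frac12,\frac12]$. With $P_z$ the Poisson kernel of the half-plane containing $z$,

$$
\log_+|F_\tau(z)|\le\tfrac12|\mathrm{Im}\,z|+\int P_z(k)\log_+|F_\tau(k)|\,dk.\tag{7.4}
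$$

On the real line,

$$
\log_+|F_\tau|^2\le|F_\tau|^2\nu_\tau'+\log_-\nu_\tau'.
$$

By (7.2) and Lemma 7.1, the measures $\log_+|F_\tau(k)|(1+k^2)^{-1}dk$ are bounded and tight as $\tau\to\infty$.

Integrating (7.4) shows that $\log_+|F_\tau|$ is bounded in $L^1_{\rm loc}(\mathbb C)$. By subharmonicity, the functions $F_\tau$ are locally bounded. Given any sequence $\tau\to\infty$, choose a subsequence along which they converge locally uniformly to an entire function $F$. Then $F(0)=1$, and by (7.1),

$$
\int|F|^2d\nu_\infty\le\liminf j_\tau.\tag{7.5}
$$

By tightness, $F$ satisfies (7.4) with $\log_+|F_\tau|\,dk$ replaced by $(1+k^2)$ times a finite measure on $\mathbb R$. So $F$ is of bounded type in both half-planes, with mean types at most $1/2$. By Krein's theorem [23, Lecture 16], it has exponential type at most $1/2$.

The function $(F(z)-1)/z$ is square integrable on $\mathbb R$, by (7.5). The Paley–Wiener theorem gives $F=e^{iz/2}\hat\psi$ with $\psi$ supported in $[0,1]$, and (7.5) shows that $\psi\in\mathcal M$. Now (7.2) and (7.5) force $\psi=\psi_\infty$ and $j_\tau\to c_*$ along the subsequence.

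Since the sequence was arbitrary, $j_\tau\to c_*$, and $\hat\psi_\tau\to\hat\psi_\infty$ locally uniformly on $\mathbb C$. All moments of $\psi_\tau$ therefore converge. The identity $(k+1)\int_0^1y^k\vartheta\,dy=\int y^{k+1}\psi_\tau$ completes the proof. ∎

## Appendix. Auxiliary facts

### A.1. Proof of Lemma 2.1

Let $I$ be the integral in (2.5), and let $\|\cdot\|_2$ be the $L^2$ norm without the factorial. The inequality $|g(0)|^2\le\|g\|_2\|g'\|_2$ on $\mathbb R$ gives

$$
|I|\le\|\partial_1U\|_2\,\|W\|_2^{1/2}\|\partial_1W\|_2^{1/2}.
$$

For the other bound, write

$$
W(u_1,u_1,\cdot)=\frac1\ell\int_0^\ell W(u_1,u_1+s,\cdot)\,ds-\int_0^\ell\Big(1-\frac s\ell\Big)\partial_2W(u_1,u_1+s,\cdot)\,ds.
$$

Integrating by parts in $u_1$ in the first term, we get

$$
|I|\le\big(2\ell^{-1/2}\|U\|_2+\ell^{1/2}\|\partial_1U\|_2\big)\|\partial_1W\|_2.
$$

Optimise in $\ell$. For a kernel of order $m$ we have $\|U\|_2^2=m!\,|U|^2$ and $\|\partial_1U\|_2^2=(m-1)!\,|\nabla U|^2$. Inserting these gives the factor $m^{3/4}$ in both bounds. ∎

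### A.2. The core

Let a real $g\in L^2(\mu)$ be orthogonal to $(1-L)C_c^\infty$. Then $(1-L^\dagger)g=0$ in the sense of distributions, where $L^\dagger$ is $L$ with $A$ replaced by $-A$. The second-order part has constant coefficients. So, by Friedrichs' lemma, the mollifications of $g$ satisfy $(1-L^\dagger)g^\delta\to0$ in $L^2_{\rm loc}$.

Pair this with $\chi_R^2g^\delta$, where $\chi_R:=\chi(H/R)$ is a smooth cut-off. Both $A$ and $S$ commute with multiplication by $\chi_R$. Letting $\delta\to0$, we get

$$
\|\chi_Rg\|^2\le\tilde\gamma\sum_{x=0,n}\|g\,\partial_{p_x}\chi_R\|^2\preceq\|g\|^2/R.
$$

Hence $g=0$, and $C_c^\infty$ is a core for $L$. The same argument applies to $L^*$. The same cut-off shows that $\mathcal C$ lies in both domains. ∎
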